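\documentclass[11pt,reqno]{article}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[hidelinks]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\spr}{spr}
\DeclareMathOperator{\tr}{tr}
\newcommand{\eps}{\varepsilon}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\uJ}{\underline{J}}

\title{Bernoulli graphings have the local spectrum,\\ and irregular random graphs are Ramanujan}
\author{Claude}
\date{Autonomous unpublished manuscript}

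\begin{document}

\maketitle

\begin{abstract}
We determine, up to unitary equivalence, the Markov operator of a Bernoulli graphing on the subspace generated by its random labels. In particular, for every ergodic unimodular random graph the random part of the spectrum equals the local spectrum. This sharpens the relative Ramanujan theorem of Jard\'on-S\'anchez and T\'oth. For unimodular Galton--Watson trees we also control the skeleton, and show that the Bernoulli graphing is Ramanujan.

The latter result comes from a version of Friedman's theorem for the configuration model with arbitrary degrees at least three. For a fixed non-constant degree distribution we prove more: the random graph is Ramanujan with high probability, and we find the asymptotic distance between its second eigenvalue and the Ramanujan bound. These results answer three questions of Jard\'on-S\'anchez and T\'oth.
\end{abstract}

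\setcounter{tocdepth}{2}
\tableofcontents

\newpage
\section{Introduction}

A unimodular random graph $(G,o)$ has a \emph{local} spectrum, that of the Markov operator $M_G$ of a single sample. It also has a \emph{global} one. Placing iid uniform labels on the vertices turns $(G,o)$ into a measure preserving graph, the \emph{Bernoulli graphing} $\cB$, and this has its own Markov operator $\cM$. The space on which $\cM$ acts is the orthogonal sum of two invariant subspaces. The \emph{structured subspace} $S$ consists of the functions that ignore the labels, and its complement $R$ is the \emph{random subspace}. We write $\sigma_S(\cB)$ and $\sigma_R(\cB)$ for the corresponding parts of the spectrum.

Jard\'on-S\'anchez and T\'oth \cite[Theorem 1.1]{JT} proved that $\sigma_R(\cB)\subseteq[-\rho(G,o),\rho(G,o)]$ when $(G,o)$ is ergodic, where $\rho(G,o)=\|M_G\|$. Our first result replaces this bound by a complete description. The terms in it are defined in Section~\ref{sec:prelim}.

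\begin{theorem}\label{thm:main}
Let $(G,o)$ be a unimodular random graph with expected spectral measure $\kappa$. Then $\cM|_R$ is unitarily equivalent to the direct sum of countably infinitely many copies of multiplication by $t$ on $L^2([-1,1],d\kappa(t))$. In particular $\sigma_R(\cB)=\supp\kappa$. If $(G,o)$ is ergodic, then
\[
\sigma_R(\cB)=\sigma(M_G)\quad\text{almost surely.}
\]
\end{theorem}

\subsection{From relatively Ramanujan to Ramanujan}

A graphing is \emph{Ramanujan} if the norm of its Markov operator on the functions of mean zero equals the local spectral radius. Bernoulli graphings of Cayley graphs and of regular trees have this property \cite{LN,BSV}, and quasi-transitive graphs were studied in \cite{BHT}. In general the property fails, by an example of Fr\k{a}czyk presented in \cite{JT}. The theorem of \cite{JT}, which is reported there to have been found independently by Greb\'ik, shows that only the structured subspace can be responsible.

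The inclusion $\sigma(M_G)\subseteq\sigma_R(\cB)$ is \cite[Theorem 3.1]{JT}. Equality was obtained there for unimodular quasi-transitive quasi-trees, using the theorem of Bordenave and Collins \cite{BC}, and \cite[Question 6.3]{JT} asks whether it always holds. Theorem~\ref{thm:main} gives a positive answer, and also identifies the spectral type and multiplicity. Its proof combines the Mass Transport Principle with the orthogonal decomposition of a product space. That decomposition is the standard tool for Bernoulli shifts of groups \cite{KT,LN}. For vertex-transitive graphs, the spectral measures of factors of iid were characterized by Backhausz and Vir\'ag \cite{BV}.

On $S$ the operator $\cM$ is that of the \emph{skeleton Markov chain}, which moves the root of the unlabelled graph. By Fr\k{a}czyk's example no general theorem can control it. We determine what happens in the basic case where the graph itself is random, answering \cite[Question 6.2]{JT}. Write
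\[
\rho_\delta=\frac{2\sqrt{\delta-1}}{\delta}
\]
for the spectral radius of the $\delta$-regular tree.

\begin{theorem}\label{thm:ugw}
Let $(T,o)$ be a unimodular Galton--Watson tree whose degree distribution has finite mean and minimum $\delta\ge3$. Then its Bernoulli graphing is Ramanujan. More precisely, the spectrum of $\cM$ on the functions of mean zero is $[-\rho_\delta,\rho_\delta]$, and this is almost surely the spectrum of $M_T$.
\end{theorem}

\subsection{Connection to irregular random graphs}

We deduce Theorem~\ref{thm:ugw} from a result on finite graphs. Friedman \cite{Fri} proved that random regular graphs are almost Ramanujan, and \cite[Question 6.1]{JT} asks for the same statement in the configuration model with a fixed degree distribution. We prove it for all degree sequences. It then turns out that in the irregular case the word ``almost'' can be deleted.

For a multigraph $G$ on $n$ vertices, let $1=\lambda_1\ge\dots\ge\lambda_n$ be the eigenvalues of $M_G$, and let $\rho(G)=\max(\lambda_2,-\lambda_n)$.

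\begin{theorem}\label{thm:finite}
Fix an integer $\delta\ge3$ and $\eps,c\in(0,1)$. Let $G$ be drawn from the configuration model with $N$ half-edges and all degrees at least $\delta$, and put
\[
\eta_N=\frac{\pi^2\rho_\delta}{2\,(\log_{\delta-1}\log N)^2}.
\]
The following hold with probability tending to $1$ as $N\to\infty$, uniformly in the degree sequence.
\begin{enumerate}[(i)]
\item $\rho(G)\le\rho_\delta+\eps$.
\item If at least $cN$ half-edges belong to vertices of degree greater than $\delta$, then
\[
\rho(G)\le\rho_\delta-(1-\eps)\eta_N.
\]
\item If at least $cN$ half-edges belong to vertices of degree $\delta$, then
\[
\min(\lambda_2,-\lambda_n)\ge\rho_\delta-(1+\eps)\eta_N.
\]
\end{enumerate}
\end{theorem}

For a fixed non-constant degree distribution with finite mean and minimum $\delta$, both (ii) and (iii) apply. Hence $\rho(G)<\rho(T,o)$ with high probability, and
\[
\frac{\rho_\delta-\rho(G)}{\eta_N}\longrightarrow1\quad\text{in probability.}
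\]
By contrast, a random regular graph is Ramanujan with limiting probability only about $69\%$, as shown by Huang, McKenzie and Yau \cite{HMY}. No upper bound on the degrees is assumed in Theorem~\ref{thm:finite}. If the sum of their squares is $O(N)$, then $G$ is simple with probability bounded away from zero \cite{Jan09}, so the theorem also holds for the uniform simple graph with these degrees.

The closest earlier work that we know of is by Dogon and Maor \cite{DM}. For bounded degrees they show that $\lambda_2\ge\rho_\delta-o(1)$ with high probability, and they leave the convergence of $\lambda_2$ to $\rho_\delta$ open. They also argue heuristically that trees of minimum degree produce eigenvalues within $O((\log\log n)^{-2})$ of $\rho_\delta$. The same scale had been predicted for the combinatorial Laplacian by Samukhin, Dorogovtsev and Mendes \cite{SDM}, and it reflects the Lifshitz tails on regular trees studied in \cite{BS}. Part (iii) is a direct implementation of these heuristics. The work lies in the upper bounds (i) and (ii).

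To prove them, we compare $M_G$ with a weighted non-backtracking operator through a form of the Ihara--Bass formula \cite{Bass}. Non-backtracking operators are used in this way in \cite{Bor,BC}. We bound the operator by Bordenave's trace method \cite{Bor}. For (ii) we first reveal part of the graph, in clusters of logarithmic size, so that every unmatched half-edge is close to a vertex of degree greater than $\delta$. The clusters then play the role of vertices, and the constant in $\eta_N$ comes from a Faber--Krahn inequality on each of them.

\vspace{0.3cm}
Section~\ref{sec:prelim} fixes notation, and Section~\ref{sec:random} proves Theorem~\ref{thm:main}. Section~\ref{sec:nb} contains the non-backtracking estimate. In Section~\ref{sec:almost} we derive Theorem~\ref{thm:finite}(i) and Theorem~\ref{thm:ugw} from it. The rest of Theorem~\ref{thm:finite} is proved in Section~\ref{sec:sharp}, and Section~\ref{sec:further} lists what remains open.

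\section{Preliminaries}\label{sec:prelim}

\subsection{Unimodular random graphs and Bernoulli graphings}

A random connected, locally finite rooted graph $(G,o)$ is \emph{unimodular} if it satisfies the \emph{Mass Transport Principle}
\[
\EE\sum_{v}f(G,o,v)=\EE\sum_vf(G,v,o)
\]
for all non-negative Borel functions $f$ of doubly rooted graphs. We assume that $G$ has an edge and that $\bar d=\EE\deg(o)<\infty$, and we write $\EE^*[X]=\EE[\deg(o)X]/\bar d$. A property that holds almost surely at the root holds almost surely at all vertices \cite[Lemma 2.3]{AL}. The graph is \emph{ergodic} if all events invariant under moving the root have probability $0$ or $1$.

The Markov operator $M_Gf(u)=\deg(u)^{-1}\sum_{v\sim u}f(v)$ is a self-adjoint contraction of $\ell^2(G,\deg)$. Let $\kappa_{G,o}$ be its spectral measure at the unit vector $\one_o/\sqrt{\deg(o)}$. The \emph{expected spectral measure} is $\kappa=\EE^*[\kappa_{G,o}]$. Its $j$-th moment is $\EE^*[p_j(o,o)]$, where $p_j$ denotes the transition probabilities of simple random walk.

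Given $G$, let $\xi$ be an iid uniform $[0,1]$-labelling of $V(G)$. The vertices of the Bernoulli graphing are the isomorphism classes of triples $(G,\xi,o)$, and its edges move the root to a neighbour. Its Markov operator is
\[
\cM f(G,\xi,o)=\frac1{\deg(o)}\sum_{v\sim o}f(G,\xi,v),
\]
which is self-adjoint for the inner product $\EE^*[f\bar g]$. The subspace $S$ consists of the functions of $(G,o)$, and $R=S^\perp$ consists of the functions with $\EE[f\mid G,o]=0$. Both are invariant, since $\cM$ commutes with averaging over $\xi$.

\subsection{The configuration model}

Attach $d_v$ half-edges to each $v$ in a finite set $V$. Let $H$ be the set of all half-edges, and assume that $N=|H|$ is even. The \emph{configuration model} is the multigraph $G$ given by a uniform perfect matching $J$ of $H$. We identify $J$ with its permutation matrix. We have $M_G=D^{-1}A$, where $D$ is the diagonal matrix of degrees and $A$ is the adjacency matrix, with loops counted twice. Loops and double edges count as cycles.

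We often reveal $J$ step by step. In a \emph{step} we choose an unmatched half-edge, using only what has been revealed, and reveal its partner. Conditionally on the steps so far, the remaining matching is uniform.

The \emph{unimodular Galton--Watson tree} with degree distribution $(p_i)$ has a root of degree $i$ with probability $p_i$. Every other vertex independently has $i-1$ children with probability proportional to $ip_i$. If the empirical degree distributions converge to $(p_i)$, and their means converge to its finite mean, then the configuration model converges locally in probability to this tree \cite[Theorem 4.1]{vdH}.

For upper bounds we may assume that the degrees are bounded.

\begin{lemma}\label{lem:split}
It suffices to prove parts (i) and (ii) of Theorem~\ref{thm:finite} when all degrees are at most $\Delta=2\delta+1$.
\end{lemma}

\begin{proof}
Split every vertex of degree greater than $\delta$ into vertices with degrees in $[\delta+1,2\delta+1]$, keeping the same matching. The resulting graph $G'$ is a configuration model that satisfies the same hypotheses. Pulling functions back from $G$ to $G'$ preserves the constants, the degree-weighted inner product and the quadratic form of the Markov operator. Hence $\rho(G)\le\rho(G')$.
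\end{proof}

\subsection{Notation}

From Section~\ref{sec:almost} on we fix $\delta\ge3$ and write $q=\delta-1$, $\zeta=q^{-1/2}$ and $\rho=\rho_\delta$. Then $\delta\rho=2/\zeta$, and for $d\ge\delta$ we have
\begin{equation}\label{eq:identities}
\rho-\zeta=\frac{(1-\zeta^2)\rho}2,\qquad
\rho d=\zeta^{-1}+(d-1)\zeta+(d-\delta)(\rho-\zeta),\qquad
\frac{\rho d}2\ge\sqrt{d-1}.
\end{equation}
The last inequality is strict for $d>\delta$.

For symmetric matrices, $X\succeq Y$ means that $X-Y$ is positive semidefinite, and $n_-(X)$ is the number of negative eigenvalues of $X$. The spectral radius of an arbitrary square matrix is denoted by $\spr$. On a space of functions on half-edges we use the standard inner product, and $\Pi$ is the orthogonal projection onto $\one^\perp$.

\section{The random spectrum is the local spectrum}\label{sec:random}

The idea is to move the root from the vertex where a function is evaluated to a vertex whose label it reads. From the new root, $\cM$ looks like $M_G$.

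\begin{proof}[Proof of Theorem~\ref{thm:main}]
For a fixed graph $G$ we have the orthogonal decomposition
\[
L^2\big([0,1]^{V(G)}\big)=\bigoplus_{U}\cH_U,
\]
where $U$ runs over the finite subsets of $V(G)$. Here $\cH_U$ consists of the functions of $\xi|_U$ that have mean zero in each of these variables. For $f\in R$, let $f_U(v)\in\cH_U$ be the corresponding component of $f(G,\cdot,v)$. Almost surely $f_\emptyset(v)=0$ for all $v$.

Let each vertex $v$ send the mass $\deg(v)\sum_{U\ni u}|U|^{-1}\|f_U(v)\|^2$ to each vertex $u$. This rule is invariant under isomorphisms, and the total mass sent by $v$ is $\deg(v)\|f(G,\cdot,v)\|^2$. The Mass Transport Principle gives
\begin{equation}\label{eq:mtp}
\|f\|^2=\frac1{\bar d}\,\EE\sum_{U\ni o}\frac1{|U|}\,\|f_U\|^2_{\ell^2(G,\deg)\otimes\cH_U}.
\end{equation}
By polarization the same formula holds for inner products. As $\cM$ moves the root and does not change the labels, $(\cM f)_U=(M_G\otimes1)f_U$. Let $\kappa_f$ be the spectral measure of $\cM$ at $f$, and let $\kappa_{f_U}$ be that of $M_G\otimes1$ at $f_U$. Then
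\begin{equation}\label{eq:mixture}
\kappa_f=\frac1{\bar d}\,\EE\sum_{U\ni o}\frac{\kappa_{f_U}}{|U|},
\end{equation}
because by \eqref{eq:mtp} both sides are finite measures on $[-1,1]$ with the same moments.

For a Borel set $E$, we have $\kappa(E)=0$ if and only if $\one_E(M_G)\one_o=0$ almost surely. In that case the same holds at every vertex. Thus
\begin{equation}\label{eq:null}
\kappa(E)=0\quad\Longleftrightarrow\quad\one_E(M_G)=0\ \text{ almost surely.}
\end{equation}
By \eqref{eq:mixture} and \eqref{eq:null}, $\kappa_f$ is absolutely continuous with respect to $\kappa$ for every $f\in R$. As $R$ is separable, spectral multiplicity theory represents $\cM|_R$ as multiplication by $t$ on a direct integral over $\kappa$, with some multiplicity function taking values in $\{0,1,\dots,\infty\}$.

Now take an orthonormal sequence $e_1,e_2,\dots$ of mean zero functions in $L^2[0,1]$, and put $f_i(G,\xi,o)=e_i(\xi(o))$. These functions lie in $R$, and
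\[
\langle\cM^jf_i,f_{i'}\rangle=\one_{\{i=i'\}}\,\EE^*[p_j(o,o)].
\]
So they generate mutually orthogonal cyclic subspaces, each with spectral measure $\kappa$. The multiplicity is therefore infinite $\kappa$-almost everywhere, which proves the unitary equivalence.

Finally, let $E$ be an open interval with rational endpoints. By \eqref{eq:null}, $E$ misses $\supp\kappa$ if and only if it misses $\sigma(M_G)$ almost surely. The event $E\cap\sigma(M_G)=\emptyset$ does not depend on the root, so in the ergodic case it has probability $0$ or $1$. It follows that $\sigma(M_G)=\supp\kappa$ almost surely.
\end{proof}

\section{Weighted non-backtracking walks}\label{sec:nb}

In this section we prove the random matrix estimate behind both upper bounds. It is an analogue for matchings of a theorem of Bordenave, Qiu and Zhang \cite{BQZ} on random permutations. We need weights that may be signed and need not be stochastic, so we give a full proof. The plan of removing tangled walks before taking a high trace is due to Friedman and Bordenave \cite{Fri,Bor}.

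\begin{proposition}\label{prop:nb}
Let $H$ be a set of even size $N$, and put $b=\log^2N$. Suppose that $H$ is partitioned into \emph{blocks} of size at most $b$, and that at most $b$ blocks are declared \emph{exceptional}. Let $W$ be a real symmetric matrix, block diagonal for this partition, such that
\begin{enumerate}[(a)]
\item in the non-exceptional blocks the diagonal is zero and every row has Euclidean norm at most $1$;
\item in the exceptional blocks all entries have absolute value at most $b$.
\end{enumerate}
Let $J$ be a uniform perfect matching of $H$. For every $\eps>0$ we have $\spr(J\Pi W)\le1+\eps$ with probability tending to $1$, uniformly in the partition and in $W$.
\end{proposition}

Put $\uJ=J-\EE J$. Its diagonal is zero, and its other entries are $J_{xy}-1/(N-1)$. Set
\[
m=\lceil(\log N)^{2/5}\rceil,\qquad\ell=\lceil(\log N)^{4/5}\rceil,\qquad X=\uJ(W\uJ)^{\ell-1}.
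\]
Note that $b^\ell$ and $e^{m^2}$ are $N^{o(1)}$, while $m\ell/\log N\to\infty$.

A \emph{walk} is a sequence $\gamma=(x_1,y_1,\dots,x_\ell,y_\ell)$ in $H$ with $x_t\ne y_t$, in which $y_t$ and $x_{t+1}$ lie in the same block and are distinct unless that block is exceptional. The entry $X_{xy}$ is the sum of
\[
\prod_{t\le\ell}\uJ_{x_ty_t}\prod_{t<\ell}W_{y_tx_{t+1}}
\]
over the walks from $x$ to $y$. The \emph{graph} of $\gamma$ has the visited blocks as vertices and the distinct pairs $\{x_t,y_t\}$ as edges. The walk can backtrack in this graph only at exceptional vertices.

For a connected multigraph whose vertices are blocks, define the \emph{excess} as
\[
\#\text{edges}-\#\text{vertices}+1+\#\text{exceptional vertices}.
\]
It does not increase on passing to a connected subgraph. A walk is \emph{tangled} if its graph has excess at least $2$. Write $X=X_0+X_1$, where $X_1$ is the contribution of the tangled walks. Both matrices are symmetric.

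\subsection{Tangled walks}

\begin{lemma}\label{lem:tangled}
With high probability $\|X_1\|\le1$.
\end{lemma}

\begin{proof}
Let $G_J$ be the multigraph that $J$ defines on the blocks. Exploring the induced ball of radius $\ell$ around a block takes $N^{o(1)}$ steps. Each step raises the excess by at most one, and does so with conditional probability at most $N^{-1+o(1)}$. So for $j=1,2$ the excess rises $j$ times with probability at most $N^{-j+o(1)}$. It starts from $0$, except for the at most $b$ exceptional centres, where it starts from $1$. Hence, with high probability, all these balls have excess at most $1$, and at most $\sqrt N$ of them have positive excess. Assume that this is the case.

We bound the absolute row sums of $X_1$ using $|\uJ_{xy}|\le J_{xy}+1/(N-1)$. After expanding the product, each move $(x_t,y_t)$ either follows $J$, or is a \emph{jump} to an arbitrary $y_t\ne x_t$ with weight $1/(N-1)$. Call a jump \emph{bad} if the ball of radius $\ell$ around the block of $y_t$ has positive excess or contains a previously visited block.

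Suppose that no jump is bad. Then the pieces of the walk between jumps are vertex-disjoint, the first piece has excess at most $1$, and the others have excess $0$. The jumps join them in a line, so the walk is not tangled. Thus every tangled walk has a bad jump.

Given the earlier part of the walk, a bad jump has at most $N^{1/2+o(1)}$ possible targets. The absolute row sums of $W$ are at most $b^2$. Summing over the set of jumps and over the position of a bad one, we bound each absolute row sum of $X_1$ by
\[
\ell\,(2b^2)^\ell N^{-1/2+o(1)}=o(1).
\]
As $X_1$ is symmetric, this also bounds its norm.
\end{proof}

\subsection{Untangled walks}

We need a moment bound of the type used in \cite{Bor}.

\begin{lemma}\label{lem:moment}
Let $e_1,\dots,e_a$ be distinct two-element subsets of $H$, and let $m_1,\dots,m_a$ be positive integers with sum $k\le N^{1/4}$. Among the $e_i$ with $m_i=1$, suppose that $s$ are disjoint from all the other pairs, and that $u$ are not. For large $N$,
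\[
\Big|\EE\prod_i\uJ_{e_i}^{\,m_i}\Big|\le2^{u+1}N^{-a}\Big(\frac{4k}{\sqrt N}\Big)^s.
\]
\end{lemma}

\begin{proof}
For each $e_i$ other than the $s$ isolated pairs, write $\uJ_{e_i}^{\,m_i}=\alpha_iJ_{e_i}+\beta_i$, where $|\alpha_i|\le1$ and $|\beta_i|=(N-1)^{-m_i}$. Expand the product. A term containing $j$ of the factors $J_{e_i}$ vanishes unless these $j$ pairs are disjoint.

Any $t$ disjoint pairs all belong to $J$ with probability $\prod_{i=1}^t(N+1-2i)^{-1}$. This equals $\EE Y^{-t}$, where $Y$ is a chi-squared variable with $N+1$ degrees of freedom. Apart from its coefficients, a non-vanishing term therefore has expectation
\[
\EE\Big[Y^{-j}\Big(\frac1Y-\frac1{N-1}\Big)^s\Big]=(N-1)^{-s}\,\EE\big[Y^{-j-s}(N-1-Y)^s\big].
\]
For $s\ge1$, Gaussian hypercontractivity for quadratic polynomials \cite[Theorem 5.10]{Jan97} gives
\[
\|N-1-Y\|_{2s}\le(2s-1)\|N-1-Y\|_2\le4k\sqrt N.
\]
Also $\EE Y^{-2j-2s}=(1+o(1))N^{-2j-2s}$. By Cauchy--Schwarz, the expectation above is at most $(1+o(1))N^{-j-s}(4k/\sqrt N)^s$ in absolute value. To sum over the terms, note that the product of $N^{-1}+|\beta_i|$ over the $a-s$ expanded factors is $(1+o(1))2^uN^{-(a-s)}$.
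\end{proof}

\begin{lemma}\label{lem:trace}
We have $\EE\tr X_0^{2m}\le N^{1+o(1)}$.
\end{lemma}

\begin{proof}
The trace is a sum over \emph{circuits}. These are cyclic sequences of $2m$ untangled walks, each starting at the half-edge where the previous one ends. Put $k=2m\ell$. Let $\Gamma$ be the union of the graphs of the walks in a circuit. Suppose that it has $v$ vertices, $e$ of them exceptional, and $a$ edges. Its excess is $\chi=a-v+1+e\le k+1$.

Call a vertex of $\Gamma$ \emph{special} if it is exceptional, is an endpoint of one of the walks, or has degree at least $3$. Every other vertex is \emph{ordinary}. An ordinary vertex has degree $2$, its two edge-ends carry different half-edges, and every passage through it uses both. In particular, $\Gamma$ has at most $2m+e$ leaves. Since $\sum_w(\deg_\Gamma(w)-2)=2(\chi-e)-2$, there are at most $2\chi+4m$ special vertices, and their degrees sum to at most
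\[
L:=6\chi+8m.
\]
So $\Gamma$ consists of at most $L$ \emph{chains}, which join special vertices and pass through ordinary ones.

The \emph{pattern} of a circuit records $\Gamma$ up to isomorphism, which vertices are exceptional, which edge-ends carry the same half-edge, and the $2m$ walks in $\Gamma$. We count the patterns of excess $\chi$. There are $k^{O(L)}$ choices for everything except the walks. For each walk we choose its endpoints and the set of chains that it uses, in at most $L^22^L$ ways. These chains form a graph of excess at most $1$, and then at most two choices remain. Indeed:
\begin{itemize}
\item If this graph has no exceptional vertex, then it has at most one cycle. It thus has at most two non-backtracking walks of length $\ell$ between given vertices, distinguished by their direction around the cycle.
\item Otherwise it is a tree with one exceptional vertex. The walk visits that vertex exactly once, and follows geodesics before and after the visit.
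\end{itemize}
Altogether there are $e^{O(mL)}$ patterns of excess $\chi$.

Fix a pattern. Define $s$ and $u$ as in Lemma~\ref{lem:moment}, with $m_i$ the number of traversals of the $i$-th edge. Two edges can share a half-edge only at a special vertex, so $u\le L$. We sum the absolute value of the product of the $W$-factors over all circuits with this pattern, choosing the half-edges separately at each vertex.

At a special vertex of degree $g$ there are at most $Nb^g$ choices, and at most $b^{2g}$ if it is exceptional. The $W$-factors at all the special vertices have product at most $b^{2m}$ in absolute value, because each walk has at most one factor from an exceptional block. An ordinary vertex with $j$ passages contributes $\sum|W_{xy}|^j$, with $x,y$ ranging over non-exceptional blocks. This is at most $N$ for $j\ge2$, and at most $bN$ for $j=1$. In the last case both incident edges are traversed once, so this case occurs at most $s+u$ times. The sum is therefore at most $N^{v-e}b^{3L+2m+s}$.

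By Lemma~\ref{lem:moment}, the pattern contributes at most
\[
N^{v-e-a}\,b^{O(L)}\Big(\frac{4kb}{\sqrt N}\Big)^s\le N^{1-\chi}\,b^{O(L)}
\]
to the expected trace. As $\log b=O(m)$, we conclude that
\[
\EE\tr X_0^{2m}\le\sum_{\chi\ge0}N^{1-\chi}e^{O(m\chi+m^2)}=N^{1+o(1)}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:nb}]
By Lemma~\ref{lem:trace} and Markov's inequality, $\|X_0\|\le N^{1/m}$ with high probability. We have $\uJ-J\Pi=\Pi/(N-1)$ and $\|W\|\le b^2$, so $(J\Pi W)^\ell$ and $(\uJ W)^\ell=XW$ differ by $o(1)$ in norm. Together with Lemma~\ref{lem:tangled} this gives, with high probability,
\[
\spr(J\Pi W)^\ell\le b^2(N^{1/m}+1)+o(1).
\]
The right-hand side is $e^{o(\ell)}$.
\end{proof}

\section{Galton--Watson trees are Ramanujan}\label{sec:almost}

\subsection{From non-backtracking walks to the Markov operator}

Let $G$ be a finite multigraph, and let $F$ be a set of edges with adjacency matrix $A_F$. Call a half-edge \emph{free} if it is not part of an edge of $F$. Let $H'$ be the set of free half-edges, assumed non-empty, and let $J'$ be their matching in $G$. Define $Q\colon\RR^V\to\RR^{H'}$ by letting $(Qf)(x)$ be the value of $f$ at the vertex of $x$. Then $\partial=Q^{\mathsf T}Q$ is the diagonal matrix that counts the free half-edges at each vertex, and $A=A_F+Q^{\mathsf T}J'Q$.

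Fix a sign $\tau\in\{1,-1\}$, which selects an end of the spectrum, and put
\[
K_\lambda=\lambda D-\tau A_F-\zeta\partial,\qquad
\Phi_\lambda=(1-\zeta^2)\,QK_\lambda^{-1}Q^{\mathsf T}-\zeta I.
\]
These matrices depend only on $F$, and they are block diagonal along the components of $(V,F)$. The following is a one-sided form of the Ihara--Bass formula.

\begin{lemma}\label{lem:criterion}
Let $0<\lambda<1$, and suppose that $K_\lambda$ is positive definite. If a symmetric matrix $W\succeq\Phi_\lambda$ satisfies $\spr(J'\Pi W)<1$, then $\tau\lambda_i\le\lambda$ for all $i\ge2$.
\end{lemma}

\begin{proof}
The matrix $E=(\tau J'-\zeta I)^{-1}=(\tau J'+\zeta I)/(1-\zeta^2)$ has $|H'|/2$ negative eigenvalues. The two Schur complements of
\[
\begin{pmatrix}K_\lambda&Q^{\mathsf T}\\Q&E\end{pmatrix}
\]
are $K_\lambda-Q^{\mathsf T}E^{-1}Q=\lambda D-\tau A$ and $E-QK_\lambda^{-1}Q^{\mathsf T}=(\tau J'-\Phi_\lambda)/(1-\zeta^2)$. Counting its negative eigenvalues in both ways gives
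\[
\frac{|H'|}2+n_-(\lambda D-\tau A)=n_-(\tau J'-\Phi_\lambda)\le n_-(\tau J'-W).
\]
For $t\in[0,1]$, the operator $\tau J'-t\Pi W$ on $\one^\perp$ is symmetric. It is invertible, since a vector in its kernel would be an eigenvector of $tJ'\Pi W$ with eigenvalue $\tau$. So its number of negative eigenvalues does not depend on $t$. At $t=0$ this number is $|H'|/2-(1-\tau)/2$. Passing from $\one^\perp$ to the whole space adds at most one negative eigenvalue. Hence $n_-(\lambda D-\tau A)\le(1+\tau)/2$.

Thus $-M_G$ has no eigenvalue above $\lambda$ if $\tau=-1$. If $\tau=1$, then $M_G$ has at most one, which must be $\lambda_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:finite}(i)]
By Lemma~\ref{lem:split} we may assume that the degrees are bounded. Take $F=\emptyset$ and $\lambda\in(\rho,1)$, so that $K_\lambda=(\lambda-\zeta)D$. Let $\theta=(\rho-\zeta)/(\lambda-\zeta)<1$. By \eqref{eq:identities}, the block of $\Phi_\lambda$ at a vertex of degree $d$ is
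\[
\frac{2\theta}{\rho d}\,\one\one^{\mathsf T}-\zeta I.
\]
Its diagonal is negative, since $2/(\rho d)\le\zeta$. Replacing the diagonal by zero therefore gives a matrix $W\succeq\Phi_\lambda$. The rows of $W$ have norm $2\theta\sqrt{d-1}/(\rho d)\le\theta$. Proposition~\ref{prop:nb}, applied to $W/\theta$, shows that $\spr(J\Pi W)<1$ with high probability. Lemma~\ref{lem:criterion} for both signs then gives $\rho(G)\le\lambda$.
\end{proof}

\subsection{The skeleton of a Galton--Watson tree}

The local spectrum of the Galton--Watson tree is well understood, see \cite{DM} and \cite[Section 6]{JT}; we include the short argument. The passage from finite graphs to the skeleton is the one suggested in \cite{JT}.

\begin{proof}[Proof of Theorem~\ref{thm:ugw}]
Orient $T$ away from the root, and use $2|f(u)f(w)|\le\zeta|f(u)|^2+\zeta^{-1}|f(w)|^2$ on each edge $u\to w$. A vertex of degree $d$ receives a total coefficient of at most $\zeta^{-1}+(d-1)\zeta\le\rho d$. Hence $\|M_T\|\le\rho$. Almost surely $T$ contains arbitrarily large balls in which all degrees are $\delta$. These carry approximate eigenfunctions for every point of $[-\rho,\rho]$, the spectrum of the $\delta$-regular tree. So $\sigma(M_T)=[-\rho,\rho]$ almost surely. By \eqref{eq:null} and Theorem~\ref{thm:main}, $\sigma_R(\cB)=[-\rho,\rho]$.

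It remains to bound $\cM$ on the mean zero functions in $S$. By density it suffices to consider a bounded real function $f$ with $\EE^*f=0$ that depends only on a ball of some radius $r$. Take configuration models $G_n$ with degrees at least $\delta$ whose degree distributions and mean degrees converge to those of $(T,o)$. Define $f_n(v)$ by applying $f$ to the ball of radius $r$ around $v$ if that ball is a tree, and let $f_n(v)=0$ otherwise.

The degrees are uniformly integrable. So, for the degree-weighted inner product normalized by $\|\one\|=1$, local convergence gives
\[
\langle f_n,\one\rangle\to0,\qquad\|f_n\|\to\|f\|,\qquad\langle M_{G_n}f_n,f_n\rangle\to\langle\cM f,f\rangle
\]
in probability. We also have $|\langle M_{G_n}f_n,f_n\rangle|\le\rho(G_n)\|f_n\|^2+\langle f_n,\one\rangle^2$. Theorem~\ref{thm:finite}(i) now yields $|\langle\cM f,f\rangle|\le\rho\|f\|^2$.
\end{proof}

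\section{Irregular random graphs are Ramanujan}\label{sec:sharp}

We now prove the remaining parts of Theorem~\ref{thm:finite}. Put $h=\log_q\log N$, so that $\eta_N=\rho\pi^2/(2h^2)$. Call a vertex \emph{heavy} if its degree exceeds $\delta$. Until Section~\ref{subsec:lower} we assume that all degrees lie in $[\delta,\Delta]$, and that at least $cN$ half-edges belong to heavy vertices.

We will apply Lemma~\ref{lem:criterion} with $\lambda<\rho$ and with a suitable set $F$ of revealed edges. The components of $(V,F)$ are called \emph{clusters}.

\subsection{Revealing the clusters}

\begin{lemma}\label{lem:reveal}
For every $\eps_0>0$ there are constants $s_0$ and $C$, and a step-by-step procedure revealing a set $F$ of edges, such that the following hold with probability at least $1-\eps_0-o(1)$.
\begin{enumerate}[(a)]
\item Every cluster has at most $C\log N$ vertices and at most one cycle. At most $\log^{3/2}N$ clusters have a cycle.
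\item The vertices that have free half-edges are covered by disjoint connected subgraphs of $(V,F)$, each of which has at most $s_0$ vertices and contains a heavy vertex.
\end{enumerate}
\end{lemma}

\begin{proof}
We stop and declare failure as soon as a cluster has two cycles. Until then, a cluster with $s$ vertices has between $s$ and $\Delta s$ free half-edges, and at least $N-2|V|\ge N/3$ half-edges are free. Call a cluster heavy if it contains a heavy vertex. The heavy clusters together have at least $c_1N$ free half-edges, where $c_1=c/\Delta$.

\smallskip
\emph{First stage.} A \emph{round} starts from an isolated vertex of degree $\delta$. It reveals partners of free half-edges of the cluster of that vertex, until this cluster is joined to a heavy one. We run rounds until all clusters are heavy. Each step ends the round with conditional probability at least $c_1$. So with high probability all rounds have $O(\log N)$ steps.

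Fix a heavy vertex $z$. Let $Y_t$ be the size of its cluster after $t$ rounds, kept constant once the stage ends or fails. The next round ends at its $j$-th step in the cluster of $z$ with conditional probability at most $(1-c_1)^{j-1}4\Delta Y_t/N$. In that case the cluster gains at most $j$ vertices. Using $e^{\gamma j}-1\le\gamma je^{\gamma j}$, we obtain for all $0<\gamma\le c_1/2$ that
\[
\EE\big[e^{\gamma Y_{t+1}}\mid\text{the first $t$ rounds}\big]\le e^{\gamma Y_t}\Big(1+\frac{C_1\gamma Y_t}N\Big)\le e^{\gamma(1+C_1/N)Y_t},
\]
where $C_1$ depends only on $c_1$ and $\Delta$. Now fix $\gamma=c_1e^{-C_1}/2$. There are at most $N$ rounds and $Y_0=1$. Iterating the inequality shows that the final size $s_z$ satisfies $\EE e^{\gamma s_z}\le e^{c_1/2}\le2$. Hence, with probability at least $1-\eps_0$,
\begin{equation}\label{eq:cells}
\sum_ze^{\gamma s_z}\le2N/\eps_0.
\end{equation}
In particular all $s_z$ are then $O(\log N)$.

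\smallskip
\emph{Second stage.} Call the clusters at the end of the first stage \emph{cells}. Each contains exactly one heavy vertex. A cell is \emph{large} if it has more than $s_0$ vertices, and \emph{small} otherwise. We reveal the partners of all free half-edges of large cells. If there is no failure, the small cells then witness (b).

To bound the sizes of the resulting clusters, condition on a first stage that satisfies \eqref{eq:cells}, and disregard later failures. Start from a large cell of size $s_z$ and run the following auxiliary exploration. Reveal the partners of the free half-edges of all discovered large cells, and of all small cells found to be adjacent to them. A large cell is discovered when a revealed edge hits it. This explores the whole final cluster. If it takes $t$ steps, the cluster has at most $2t$ vertices, since each cell has at least as many free half-edges as vertices.

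A large cell of size $s$ accounts for at most $Bs$ steps, where $B=\Delta(1+\Delta s_0)$. Let $Z_i$ be the size of the large cell newly discovered at step $i$, or $0$ if there is none. For $i=O(\log N)$, \eqref{eq:cells} gives
\[
\EE\big[e^{\gamma Z_i/2}\mid\text{earlier steps}\big]\le1+\frac{8\Delta}{\eps_0}\sup_{s>s_0}se^{-\gamma s/2}\le e^{\gamma/(4B)},
\]
provided that $s_0$ is a large enough constant. If the exploration lasts more than $t$ steps, then $B(s_z+Z_1+\dots+Z_t)>t$. For $t=\lceil8B\gamma^{-1}\log N\rceil$ this has probability at most
\[
e^{\gamma s_z/2}e^{-\gamma t/(4B)}\le e^{\gamma s_z/2}N^{-2}.
\]
Sum over $z$ using \eqref{eq:cells}. We conclude that, outside an event of probability $\eps_0+o(1)$, no cluster exceeds $C\log N$ vertices before the procedure ends or fails.

\smallskip
\emph{Cycles.} While this size bound holds, each step joins a cluster to itself with conditional probability $O(\log N/N)$. So with high probability at most $\log^{3/2}N$ steps do so. While both bounds hold, the clusters with a cycle contain $O(\log^{5/2}N)$ half-edges in total. Failure requires a step that starts and ends at such half-edges. Their set only grows, so $O(\log^{5/2}N)$ steps start at one of them. Each of these steps causes failure with conditional probability $O(\log^{5/2}N/N)$. Hence failure with both bounds in force has probability $o(1)$.
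\end{proof}

In the next two subsections $F$ is a fixed set that satisfies (a) and (b). The constants may depend on $\delta$, $s_0$ and $C$, but not on $F$ or $N$.

\subsection{A Faber--Krahn inequality}

The next lemma is where the constant in $\eta_N$ arises. It is related to the Faber--Krahn inequality on regular trees \cite{Pru}, but we prove the form that we need directly.

\begin{lemma}\label{lem:fk}
There is a constant $c_2>0$ such that $K_\rho\succeq c_2\partial$. Moreover, $K_\rho\succeq(1-o(1))\eta_ND$.
\end{lemma}

\begin{proof}
The \emph{core} of a cluster is its cycle, or an arbitrary vertex if the cluster is a tree. Orient each cycle cyclically, and all other edges of $F$ away from the cores. Every in-degree is then at most $1$. Comparing coefficients with the help of \eqref{eq:identities} gives
\[
f^{\mathsf T}K_\rho f\ge\sum_{u\to w}\big(\zeta^{1/2}f(u)-\tau\zeta^{-1/2}f(w)\big)^2+(\rho-\zeta)\sum_u(d_u-\delta)f(u)^2.
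\]
Consider the terms that belong to one of the subgraphs in (b). If they all vanish, then $f$ vanishes at a heavy vertex, and hence on the whole subgraph. So they form a positive definite quadratic form there. Only finitely many such forms can occur, and the subgraphs are disjoint. This proves $K_\rho\succeq c_2\partial$.

For the second claim, fix $\eps\in(0,1)$ and put $\omega=(1-\eps)\pi/h$. Choose a constant $x_0\ge1$ with $\zeta x_0/(x_0+1)\ge\zeta-\eps c_2$. For $1\le r\le\Delta C\log N$, write $x=x_0+\log_qr$ and define
\[
\varphi(r)=\zeta\,\frac{\sin(\omega x)}{\sin(\omega(x+1))}=\zeta\big(\cos\omega-\sin\omega\,\cot(\omega(x+1))\big).
\]
For large $N$ we have $\omega(x+1)\le(1-\eps/2)\pi$ throughout this range. So $\varphi$ is positive and increasing, and $\varphi\le\zeta+o(1)$. Since $\sin t/t$ decreases on $(0,\pi)$, we have $\varphi(1)\ge\zeta-\eps c_2$. As a function of $x$, the ratio of the second derivative of $\varphi$ to the first is $-2\omega\cot(\omega(x+1))$, which is at most $\log q$ for large $N$. Therefore $\varphi$ is concave as a function of $r$. Finally, for $r\ge q$,
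\begin{equation}\label{eq:phi}
\frac1{\varphi(r)}+q\,\varphi(r/q)=2\sqrt q\cos\omega=\delta\rho\cos\omega.
\end{equation}

Regard each free half-edge as a leaf attached to its vertex, and give it the value $r=1$. A vertex $u$ outside the core then has $d_u-1\ge q$ children. Let $r_u$ be the sum of their values, that is, the number of leaves below $u$. By monotonicity and concavity, any $q$ of the children $w$ have $\sum\varphi(r_w)\le q\varphi(r_u/q)$. Each of the others has $\varphi(r_w)\le\rho\cos\omega$, as $\zeta<\rho$. So \eqref{eq:phi} gives
\[
\frac1{\varphi(r_u)}+\sum_{w\text{ child of }u}\varphi(r_w)\le d_u\,\rho\cos\omega.
\]

On an edge $u\to w$ outside the core, use $2|f(u)f(w)|\le\varphi(r_w)f(u)^2+f(w)^2/\varphi(r_w)$. On a cycle edge, use $2|f(u)f(w)|\le f(u)^2+f(w)^2$. At each free half-edge, use $\zeta-\eps c_2\le\varphi(1)$. A core vertex of degree $d$ receives a total coefficient of at most $2+(d-2)\zeta+o(1)$. This is less than $d\rho\cos\omega$ for large $N$, since $d\rho-(d-2)\zeta\ge\zeta^{-1}+\zeta>2$ by \eqref{eq:identities}. We obtain
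\[
\tau A_F+(\zeta-\eps c_2)\partial\preceq\rho\cos\omega\,D.
\]
Together with the first claim, this gives
\[
(1+\eps)K_\rho\succeq K_\rho+\eps c_2\partial\succeq\rho(1-\cos\omega)D.
\]
Now $\rho(1-\cos\omega)=((1-\eps)^2+o(1))\eta_N$, and $\eps$ was arbitrary.
\end{proof}

\subsection{The Green function of a cluster}

By Lemma~\ref{lem:fk}, $K_\rho$ is invertible. We next show that $\Phi_\rho$ meets the requirements on the weights with room to spare.

\begin{lemma}\label{lem:green}
There is a constant $c_3\in(0,1)$ such that for every free half-edge $x$ at a vertex $v$ of a tree cluster,
\[
(\Phi_\rho)_{xx}\le-c_3,\qquad
\Big(\sum_{y\ne x}(\Phi_\rho)_{xy}^2\Big)^{1/2}\le1-c_3,\qquad
\|K_\rho^{-1}\one_v\|^2=O(h).
\]
\end{lemma}

\begin{proof}
The cluster is bipartite, so the matrices for the two signs are conjugate by a diagonal matrix of signs. We may thus take $\tau=1$. Root the cluster at $v$, and attach a leaf for each free half-edge other than $x$. Each vertex $u$ of the cluster now has $d_u-1$ children. Sums over $w$ below run over these children.

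Set $\zeta_y=\zeta$ at the leaves, and define recursively $\zeta_u^{-1}=\rho d_u-\sum_w\zeta_w$. By \eqref{eq:identities},
\begin{equation}\label{eq:cavity}
\zeta_u^{-1}-\zeta^{-1}=(d_u-\delta)(\rho-\zeta)+\sum_w(\zeta-\zeta_w).
\end{equation}
By induction $1/\Delta\le\zeta_u\le\zeta$. Put
\[
t_u=\frac{1-\zeta\zeta_u}{1-\zeta^2}\ge1,\qquad\Sigma_u=\sum_w(t_w-1).
\]
Let $g=(1-\zeta^2)K_\rho^{-1}\one_v$. Gaussian elimination from the leaves gives $(K_\rho^{-1})_{vv}=(\zeta_v^{-1}-\zeta)^{-1}$, and
\[
g(u)=\frac1{t_v}\prod_{u'\in[v,u]}\zeta_{u'},
\]
where $[v,u]$ is the path from $v$ to $u$, including both ends.

The triangle inequality and \eqref{eq:identities} give, respectively,
\[
\Big(\sum_wt_w^2\Big)^{1/2}\le\sqrt{d_u-1}+\Sigma_u,\qquad
\frac{t_u}{\zeta_u}=\frac{d_u(\rho-\zeta)+\sum_w(\zeta-\zeta_w)}{1-\zeta^2}=\frac{\rho d_u}2+\frac{\Sigma_u}\zeta.
\]
Define $\psi(v)=1$, and $\psi(w)=t_wg(u)$ for each child $w$ of $u$. Then $\psi(u)=t_ug(u)/\zeta_u$ at every vertex of the cluster. It follows that
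\begin{equation}\label{eq:flow}
\sum_w\psi(w)^2\le\beta_u^2\,\psi(u)^2,\qquad\text{where}\quad
\beta_u=\frac{\sqrt{d_u-1}+\Sigma_u}{\rho d_u/2+\Sigma_u/\zeta}\le1.
\end{equation}
For $y\ne x$ in the cluster we have $(\Phi_\rho)_{xy}=\psi(y)$, as $t_y=1$. Iterating \eqref{eq:flow} gives $\sum_{y\ne x}(\Phi_\rho)_{xy}^2\le\beta_v^2$. Also $(\Phi_\rho)_{xx}=g(v)-\zeta\le\zeta_v-\zeta$.

By (b), the cluster has a heavy vertex within distance $s_0$ of $v$. Applying \eqref{eq:cavity} along the path from it to $v$, we see that $\zeta-\zeta_u$ is bounded below by a positive constant on that path. This proves the first bound. It also shows that either $v$ is heavy, or $\Sigma_v$ is bounded below by a positive constant. In both cases $\beta_v$ is bounded away from $1$, which proves the second bound.

For the third, \eqref{eq:flow} shows that $\psi^2$ has sum at most $1$ on each level of the tree. As $g(u)\le\psi(w)$ for any child $w$ of $u$, the same is true of $g^2$. So the levels up to $h$ contribute at most $h+1$ to $\|g\|^2$. On deeper levels $g(u)^2\le\zeta^{2h}=1/\log N$, and by (a) these levels contribute at most $C$.
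\end{proof}

\subsection{The upper bound}

\begin{proof}[Proof of Theorem~\ref{thm:finite}(ii)]
By Lemma~\ref{lem:split} we may assume that the degrees are at most $\Delta$. Fix $\eps_0>0$, and condition on an outcome of the procedure of Lemma~\ref{lem:reveal} that satisfies (a) and (b). Then $|H'|\ge N/3$, and $J'$ is a uniform matching of $H'$. Fix a sign $\tau$, and put $\lambda=\rho-(1-\eps)\eta_N$.

By Lemma~\ref{lem:fk}, for large $N$,
\begin{equation}\label{eq:coercive}
K_\lambda=K_\rho-(1-\eps)\eta_ND\succeq\frac\eps2K_\rho\succeq\frac{\eps c_2}2\,Q^{\mathsf T}Q.
\end{equation}
So $K_\lambda$ is positive definite, and $\|QK_\lambda^{-1}Q^{\mathsf T}\|\le2/(\eps c_2)$. Hence both $\Phi_\lambda$ and the positive semidefinite matrix $\Psi=\Phi_\lambda-\Phi_\rho$ have bounded norm.

Diagonalizing $D^{-1/2}K_\rho D^{-1/2}$ and using the first inequality in \eqref{eq:coercive}, we find
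\[
K_\lambda^{-1}-K_\rho^{-1}\preceq\frac{2\eta_N}\eps\,K_\rho^{-1}DK_\rho^{-1}.
\]
Let $x$ be a free half-edge of a tree cluster. By the third bound of Lemma~\ref{lem:green}, $\Psi_{xx}=O(\eta_Nh)=O(1/h)$. Consequently
\[
\sum_y\Psi_{xy}^2=(\Psi^2)_{xx}\le\|\Psi\|\,\Psi_{xx}=O(1/h).
\]
The other two bounds of Lemma~\ref{lem:green} now show that, for large $N$, the entry $(\Phi_\lambda)_{xx}$ is negative and the rest of its row has norm at most $\theta:=1-c_3/2$.

Let $W$ be obtained from $\Phi_\lambda$ by setting the diagonal to zero in the tree clusters. Then $W\succeq\Phi_\lambda$, and $W$ depends only on $F$. Take the sets of free half-edges of the clusters as blocks, and declare those of the clusters with a cycle exceptional. By (a), and since the entries of $\Phi_\lambda$ are bounded, $W/\theta$ satisfies the hypotheses of Proposition~\ref{prop:nb} on $H'$. So $\spr(J'\Pi W)<1$ with high probability.

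Applying Lemma~\ref{lem:criterion} for both signs, we get $\rho(G)\le\lambda$ with probability at least $1-\eps_0-o(1)$. As $\lambda$ does not depend on $\eps_0$, and $\eps_0$ was arbitrary, the proof is complete.
\end{proof}

\subsection{The lower bound}\label{subsec:lower}

Here the degrees need not be bounded. We find two trees of the kind proposed in \cite{SDM,DM}.

\begin{proof}[Proof of Theorem~\ref{thm:finite}(iii)]
Let $k$ be the largest integer with $q^{k+1}\le\log N/(4\log(2/c))$. Then $k=h+O(1)$. Let $\mathsf T$ be the rooted tree of depth $k$ in which every vertex above the last level has $q$ children. It has fewer than $q^{k+1}$ vertices.

We make $\lfloor N^{1/3}\rfloor$ trials. Each starts at an untouched vertex of degree $\delta$, and tries to grow a copy of $\mathsf T$ one edge at a time. The trial is abandoned as soon as a step does not lead to an untouched vertex of degree $\delta$. If the copy is completed, we also reveal all remaining edges at its vertices.

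In total there are $O(N^{1/3}\log N)$ steps. So each step leads to an untouched vertex of degree $\delta$ with conditional probability at least $c/2$, and each trial succeeds with conditional probability at least $N^{-1/4}$. With high probability at least two trials succeed. Moreover, the probability that some step leads to an already touched vertex of degree $\delta$ is $O(N^{-1/3}\log^2N)$. Thus, with high probability, $G$ contains two disjoint induced copies of $\mathsf T$ with no edges between them, all of whose vertices have degree $\delta$ in $G$.

The function equal to $q^{-j/2}\sin(\pi(j+1)/(k+2))$ on level $j$ is an eigenfunction of the adjacency matrix of $\mathsf T$, with eigenvalue $2\sqrt q\cos(\pi/(k+2))$. Placing it on the two copies gives a two-dimensional space on which the Rayleigh quotient of $M_G$ equals $\rho\cos(\pi/(k+2))$. Multiplying it by $(-1)^j$ reverses the sign of the quotient. Therefore
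\[
\min(\lambda_2,-\lambda_n)\ge\rho\cos\frac\pi{k+2}=\rho-(1+o(1))\eta_N.\qedhere
\]
\end{proof}

\section{Further directions}\label{sec:further}

Theorem~\ref{thm:finite} concerns the Markov operator only. The theorem of Bordenave and Collins for random lifts controls all polynomials in the random permutations at once, and we do not know whether it has an analogue here.

\begin{question}
Fix a bounded degree distribution with minimum at least $3$. Consider an isomorphism-invariant self-adjoint operator of finite range on trees, and let it act on a finite graph through the universal cover. Does its spectrum on the configuration model converge in the Hausdorff distance to its spectrum on the Bernoulli graphing of the Galton--Watson tree?
\end{question}

Parts (ii) and (iii) of Theorem~\ref{thm:finite} suggest that the extreme eigenvalues come from the largest trees of degree $\delta$. Our proof does not locate the eigenvectors.

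\begin{question}
For a fixed non-constant degree distribution with minimum at least $3$, is the eigenvector of $\lambda_2$ concentrated on $(\log N)^{O(1)}$ vertices with high probability?
\end{question}

\end{document}
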